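# A finite-dimensional complex Lie algebra is determined by its derived category

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two finite-dimensional Lie algebras over an algebraically closed field of characteristic zero are isomorphic if their universal enveloping algebras are derived equivalent. This solves the isomorphism problem for enveloping algebras of finite-dimensional complex Lie algebras and proves a conjecture of Tikaradze. For solvable Lie algebras we solve the isomorphism problem over every field of characteristic zero.

## 1. Introduction

Berger and Moerdijk [BM] attach a derived category $\mathcal D_{\mathcal P}(A)$ to an algebra $A$ over an operad $\mathcal P$, and prove that it is invariant under weak equivalences. Their starting point is the question of when two algebras have equivalent derived categories. For the Lie operad in characteristic zero, $\mathcal D_{\rm Lie}(\mathfrak g)$ is the derived category of $U(\mathfrak g)$, and the question contains two open problems.

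* **The isomorphism problem** (Bergman [Be, p. 187]). Does the associative algebra $U(\mathfrak g)$ determine $\mathfrak g$?
* **Tikaradze's conjecture** [T1, Conjecture 1]. The derived category of $U(\mathfrak g)$ determines a finite-dimensional complex Lie algebra $\mathfrak g$.

**Previous results.** The strongest result on the first problem is due to Campos, Petersen, Robert-Nicoud and Wierstra [CPRW], who settled it for nilpotent Lie algebras in characteristic zero. It was also known in dimension at most three [CKL], for solvable algebras of dimension four [VSU], and for complex semisimple algebras (see [T1]). Tikaradze proved his conjecture for a class of centreless algebraic Lie algebras with polynomial invariants, including the semisimple and algebraic Frobenius ones [T1]. He recovered $\mathfrak g/Z(\mathfrak g)$ for algebraic Lie algebras with polynomial invariants and no proper semi-invariants [T2]. In positive characteristic the answer is negative [RU].

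All Lie algebras below are finite-dimensional. All isomorphisms and equivalences are linear over the ground field.

**Theorem A.** *Let $\mathfrak g,\mathfrak g'$ be Lie algebras over an algebraically closed field $k$ of characteristic zero. If $U(\mathfrak g)$ and $U(\mathfrak g')$ are derived equivalent, then $\mathfrak g\cong\mathfrak g'$. In particular this holds if they are isomorphic or Morita equivalent.*

**Theorem B.** *Let $\mathfrak g,\mathfrak g'$ be Lie algebras over any field of characteristic zero, with $\mathfrak g$ solvable. If $U(\mathfrak g)\cong U(\mathfrak g')$, then $\mathfrak g\cong\mathfrak g'$.*

For non-solvable algebras over a field that is not algebraically closed, we obtain only an isomorphism over a finite extension. We make no claim in infinite dimension.

**Method.** As in [BK] and [T1], we reduce modulo a large prime $p$ and use the Poisson bracket on the centre. The centre contains a Poisson polynomial ring, the $p$-centre, whose linear part is the Lie algebra. But isomorphisms need not preserve the $p$-centre, and the whole centre is not known in general.

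Two facts overcome this. First, suitable generators of one $p$-centre are *separable* over the other, because they are killed by derivations coming from characteristic zero. Second, the separable part of the centre has a branch at the origin on which every element has a Taylor expansion. The linear terms of these expansions give an isomorphism of nilshadows. A comparison of torus actions then corrects it to an isomorphism of the Lie algebras.

Every object attached to $\mathfrak g$ has a primed counterpart attached to $\mathfrak g'$. Every argument has a mirror image exchanging left and right. We assume $\mathfrak g\ne0$.

## 2. The nilshadow and a local ring

We recall the classical semisimple splitting. Let $\mathfrak s$ be a Levi subalgebra and put
$$\mathfrak n=[\mathfrak g,\operatorname{rad}\mathfrak g],\qquad \mathfrak d=[\mathfrak g,\mathfrak g]=\mathfrak s\oplus\mathfrak n,\qquad \mathfrak r=\mathfrak g/\mathfrak n=\mathfrak s\times\mathfrak a,$$
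with $\mathfrak a$ abelian. The ideal $\mathfrak n$ is nilpotent and kills every finite-dimensional simple module [D, §1.7]. We regard $\mathfrak a^*$ as the space of characters of $\mathfrak g$.

Choose a nilpotent subalgebra $\mathfrak c\subset\operatorname{rad}\mathfrak g$ that commutes with $\mathfrak s$ and maps onto $\mathfrak a$. A Cartan subalgebra of the centraliser of $\mathfrak s$ in the radical will do. Let $\mathfrak g=\bigoplus\mathfrak g_\mu$ be the decomposition into generalised weight spaces for $\mathfrak c$. The weights lie in $\mathfrak a^*$. We have $\mathfrak s+\mathfrak c\subset\mathfrak g_0$, and $\mathfrak g_\mu\subset\mathfrak n$ for $\mu\ne0$.

Let $\Lambda\subset\mathfrak a^*$ be the group generated by the weights. The torus $T$ with character group $\Lambda$ acts on $\mathfrak g$. Put $\mathfrak t=\operatorname{Hom}(\Lambda,k)$ and $\mathfrak l=\mathfrak g\rtimes\mathfrak t$. Define $\sigma:\mathfrak g\to\mathfrak t$ by $\sigma(x)(\mu)=\mu(x)$, and put $x^\circ=x-\sigma(x)$.

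The elements $x^\circ$ form an ideal $N$ of $\mathfrak l$, which we call the *nilshadow*. We identify $N$ with $\mathfrak g$ as a graded vector space. Then
$$[x,y]=[x,y]_N+\nu(x)y-\mu(y)x\qquad(x\in\mathfrak g_\mu,\ y\in\mathfrak g_\nu).\tag{1}$$

The solvable ideal $\mathfrak u=\mathfrak n+\mathfrak c^\circ$ of $\mathfrak l$ is spanned by ad-nilpotent elements, so it is nilpotent. Hence $\mathfrak l=(\mathfrak s\times\mathfrak t)\ltimes\mathfrak u$ is the Lie algebra of a connected algebraic group $G\supset T$ with unipotent radical $\exp\mathfrak u$. Fix an embedding $G\subset GL_d$. Call a matrix *integral* if it is diagonalisable with integer eigenvalues.

Fix a basis $\mathcal B=\mathcal B_0\cup\mathcal B_1$ of $\mathfrak g$ as follows. The set $\mathcal B_0$ is a basis of $\mathfrak d$ consisting of nilpotent elements of $\mathfrak s$ and weight vectors of $\mathfrak n$. The set $\mathcal B_1\subset\mathfrak c$ lifts a basis of $\mathfrak a$. Let $t_1,\dots,t_r$ be a basis of $\operatorname{Hom}(\Lambda,\mathbb Z)$. The nilpotent matrices $x^\circ$ $(x\in\mathcal B)$ and the integral matrices $t_j$ form a basis of $\mathfrak l$.

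Put
$$A=U(\mathfrak g),\quad J=\mathfrak nA,\quad Q=\operatorname{Frac}A,\quad \Delta=\operatorname{Frac}(A/J),\quad \widehat Q=\operatorname{Frac}U(\mathfrak l).$$
The next standard lemma holds in every characteristic.

**Lemma 2.1.** *The set $A\smallsetminus J$ is an Ore set. The localisation $\mathcal A$ is a Noetherian local ring with residue ring $\Delta$. Its maximal ideal $\mathfrak J$ satisfies $\mathfrak J^j\cap A=J^j$.*

*Proof.* A PBW basis adapted to the lower central series of $\mathfrak n$ shows that $\operatorname{gr}_JA$ is an enveloping algebra, hence a domain. The Rees ring of $J$ is a quotient of the enveloping algebra of $\mathfrak g\oplus\mathfrak nz\oplus[\mathfrak n,\mathfrak n]z^2\oplus\cdots$. So it is Noetherian, and the Artin–Rees lemma holds for $J$.

Define the rank of a finitely generated module killed by a power of $J$ as the sum of the $A/J$-ranks of its $J$-adic layers. It is additive. If $c\notin J$, multiplication by $c$ is injective on $A/J^j$, so $A/(cA+J^j)$ has rank zero.

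Suppose that $\{b:ab\in cA\}\subset J$ for some $a\in A$. Then the submodule $W\subset A/cA$ generated by $a$ has $W/WJ\cong A/J$. By Artin–Rees this is a subquotient of some $A/(cA+J^j)$, a contradiction. This proves the Ore condition. The last assertion holds because $\operatorname{gr}_JA$ is a domain. ∎

## 3. Consequences of a derived equivalence

Assume that $A$ and $A'$ are derived equivalent. Bounded or unbounded derived categories may be used. By [Ri, Ke] there is a two-sided tilting complex $X$ of $A$–$A'$-bimodules. It is perfect on each side, derived tensor product with it on either side is an equivalence, and the right action identifies $A'$ with $\operatorname{RHom}_A(X,X)$.

Call a bimodule *finite* if it is finitely generated on each side. The cohomology bimodules of $X$ are finite. A finite bimodule has the same Gelfand–Kirillov dimension on both sides [KL, Ch. 5].

**Proposition 3.1.** *There is an identification $\mathcal A=\mathcal A'$, hence $Q=Q'$, such that $Q$ contains a nonzero finite $A$–$A'$-subbimodule $M$.*

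If $A=A'$ this is immediate. Indeed $J$ is the intersection of the annihilators of the finite-dimensional simple modules, so $J=J'$, and we take $M=A$.

*Proof.* Let $H$ be a finite $A$–$A'$-bimodule. Let $S$ be a composition factor of the $\Delta$–$A'$-bimodule $\Delta\otimes_AH$. Then $S=\Delta H_1$ for a finite subbimodule $H_1\subset S$, which is torsion-free over $A/J$.

We claim that $H_1J'=0$. Otherwise $\Delta H_1J'=S$, so $H_1/H_1J'$ is torsion on the left. Being finitely generated on the right, it is killed by a nonzero ideal $I$ of $A/J$. Choose a nonzero left linear map $h:H_1\to A/J$. Finite-dimensional simple modules separate the elements of $A/J=U(\mathfrak s)\otimes S(\mathfrak a)$ [D, §2.5]. So some such right module $L$ has $LI\,h(H_1)\ne0$. Then $LI=L$, and $W=L\otimes_AH_1$ is a nonzero finite-dimensional $A'$-module with $W=WJ'$. This is impossible, and the claim follows.

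Comparing the two dimensions of $H_1$ gives $\dim\mathfrak r\le\dim\mathfrak r'$. Some factor $S$ exists: $\Delta\otimes^L_AX\ne0$, so $\Delta\otimes_AH^j(X)\ne0$ for some $j$ by Nakayama's lemma over $\mathcal A$. By symmetry, $\dim\mathfrak r=\dim\mathfrak r'$.

The right $A'/J'$-torsion of $H_1$ is a subbimodule of dimension less than $\dim\mathfrak r$. It is torsion-free on the left, so it is zero. Hence each $c\in A'\smallsetminus J'$ acts injectively, and so bijectively, on each $S$, and thus on $\Delta\otimes_AH$. By Nakayama's lemma and the Noetherian property it acts bijectively on $\mathcal A\otimes_AH$.

By symmetry, $Y=\mathcal A\otimes_AX\otimes_{A'}\mathcal A'$ is quasi-isomorphic both to $\mathcal A\otimes_AX$ and to $X\otimes_{A'}\mathcal A'$. Therefore
$$\operatorname{RHom}_{\mathcal A}(Y,Y)=\operatorname{RHom}_A(X,X)\otimes_{A'}\mathcal A'=\mathcal A'.$$

We finish with the usual argument for local rings (cf. [Y]). A minimal complex of finite free modules with extreme degrees $a<b$ has a self-map of degree $b-a$ that is not null-homotopic. So $Y$ has a single cohomology module $H^j(Y)$, which is free over $\mathcal A$. Its rank is one because $\mathcal A'$ is a domain. A basis vector identifies $\mathcal A'$ with $\mathcal A$. Take for $M$ the image of $H^j(X)$. ∎

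For $y\in\mathfrak c'$, let $\varphi_y$ be its image in $\Delta=\Delta'$. It is central. For $\mu\in\mathfrak a^*$, let $\partial_\mu$ be the derivation of $\Delta$ with $\partial_\mu(x)=\mu(x)$ for $x\in\mathfrak r$.

**Proposition 3.2.** *There is an isomorphism $\Lambda\to\Lambda'$, $\mu\mapsto\mu'$, such that*
$$\partial_\mu\varphi_y=\mu'(y)\quad(y\in\mathfrak c'),\qquad\qquad \mathfrak n'_{\mu'}\subset\mathfrak n_\mu\mathcal A+\mathfrak J^2.\tag{2}$$

*Proof.* Put $V=\mathfrak n/[\mathfrak n,\mathfrak n]$. Its weights generate $\Lambda$. The $\Delta$-bimodule $\mathfrak J/\mathfrak J^2=V\otimes\Delta$ is the sum of the subbimodules $\mathcal V_\mu=V_\mu\otimes\Delta$, which are the generalised eigenspaces of $\operatorname{ad}\mathfrak a$. There is a second decomposition for $\operatorname{ad}\mathfrak a'$, and the two actions commute. Suppose that $\mathcal W=\mathcal V_\mu\cap\mathcal V'_{\mu'}\ne0$ for some weights $\mu,\mu'$.

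Let $\mathfrak h$ be a Cartan subalgebra of $\mathfrak s$. Identify the centre $\mathcal Z$ of $U(\mathfrak r)$ with the Weyl group invariant polynomials on $\mathfrak h^*\times\mathfrak a^*$. The centre of $\Delta$ is $\operatorname{Frac}\mathcal Z$ [D, §4.2]. For a weight $\omega$ of $\mathfrak h$ in $V_\mu$, let $P_\omega\subset\mathcal Z\otimes\mathcal Z$ be the prime ideal of functions vanishing at all pairs $(\zeta+(\omega,\mu),\zeta)$.

We use an argument of Kostant. The tensor product of $V_\mu$ with a Verma module is filtered by Verma modules whose parameters are shifted by the $(\omega,\mu)$. The Verma modules are jointly faithful. So a product of the ideals $P_\omega$ kills the bimodule $V_\mu\otimes U(\mathfrak r)$, and hence kills $\mathcal W$.

Thus some $P_\omega$ kills a nonzero element of $\mathcal W$. This element is also killed by a power of $\varphi_y\otimes1-1\otimes\varphi_y-\mu'(y)$. The domain $(\mathcal Z\otimes\mathcal Z)/P_\omega$ is finite over either copy of $\mathcal Z$, so it becomes a field when the nonzero elements of $\mathcal Z$ are inverted. It follows that
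$$\varphi_y(\zeta+(\omega,\mu))=\varphi_y(\zeta)+\mu'(y).$$
Iterating shows that the derivative of the rational function $\varphi_y$ in the direction $(\omega,\mu)$ is $\mu'(y)$. Averaging over the Weyl group gives $\partial_\mu\varphi_y=\mu'(y)$.

So $\mu$ determines $\mu'$ by an additive rule, and symmetrically $\mu'$ determines $\mu$. This gives the isomorphism, and shows that $\mathcal V_\mu=\mathcal V'_{\mu'}$. ∎

## 4. Derivations

Put $E=\operatorname{Frac}S(\mathfrak l)$, and let $\chi:\mathfrak l\to E$ be the generic point of $\mathfrak l^*$. Write $\dim\mathfrak l=n=2m+i$, where $2m$ is the dimension of a generic coadjoint orbit. The stabiliser $\mathfrak l_\chi\subset E\otimes\mathfrak l$ is abelian of dimension $i$ (Duflo–Vergne, [D, §1.11]). Over $\overline E$, the identity component of $G_\chi$ is the product of a vector group of some dimension $u$ and a torus of dimension $i-u$.

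Rational semi-invariants of $G$ are quotients of polynomial semi-invariants. The homogeneous components of a semi-invariant are semi-invariants of the same weight. So Rosenlicht's theorem gives homogeneous $f_1,\dots,f_i\in E^G$ whose differentials form a basis of $\mathfrak l_\chi$.

**Lemma 4.1.** *There are derivations $D_1,\dots,D_u$ and central elements $\hat f_1,\dots,\hat f_u$ of $\widehat Q$ such that:*

1. *$D_a(\mathfrak t)=0$, and $D_a(\mathfrak l)$ lies in a finite-dimensional rational $G$-submodule of $\widehat Q$;*
2. *$\det(D_a\hat f_b)\neq0$.*

*Proof.* Let $\pi$ be the Poisson bivector on $\mathfrak l^*$. Contracting $\pi^m$ with a constant volume form gives $q\,df_1\wedge\dots\wedge df_i$, where $q$ is a nonzero rational semi-invariant. By generic smoothness, $f=(f_1,\dots,f_i)$ is smooth wherever it is defined and $P(f)\ne0$, for some nonzero polynomial $P$.

Invert the numerators and denominators of the $f_b$, of $q$ and of $P(f)$. We obtain a $G$-stable affine open set $O=\{e\ne0\}$, with $e$ a semi-invariant, on which $f$ is smooth and $\pi$ has rank $2m$. Orbits are therefore open and closed in the fibres of $f|_O$. In particular the orbit $G\chi$, over $\overline E$, is affine.

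The group $G_\chi$ fixes each $df_b(\chi)$, so its identity component is central. By transfer, every homomorphism from that component to $\mathbb G_a$ extends to a homomorphism $\psi:G_\chi\to\mathbb G_a$. The associated $\mathbb G_a$-torsor over the affine variety $G\chi$ is trivial. So there is a regular function $w$ on $G$ with $w(gh)=w(g)+\psi(h)$ for $h\in G_\chi$. Averaging, we may take $w$ invariant under left translation by $T$.

Differentiating $w$ by left translations gives a 1-cocycle $\mathfrak l\to\overline E[G\chi]$. It vanishes on $\mathfrak t$, and its value at $\chi$ restricts to $\pm d\psi$ on $\mathfrak l_\chi$. Extend it by zero to the rest of the fibre.

Formation of cocycles vanishing on $\mathfrak t$ commutes with the flat base change $k[f]\to\overline E$. So there are $u$ cocycles $\delta_a:\mathfrak l\to k[O]$, vanishing on $\mathfrak t$, whose restrictions to $\mathfrak l_\chi$ are independent over $E$. Take homogeneous components of their numerators, and replace each denominator by one of its nonzero homogeneous components. This lets us assume that each $\delta_a$ is homogeneous, with values in $e_a^{-1}S(\mathfrak l)$ for a homogeneous semi-invariant $e_a$. View $\delta_a$ as a derivation of $E$. After renumbering the $f_b$, we have $\det(\delta_af_b)_{a,b\le u}\ne0$.

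Symmetrisation $\operatorname{sym}:S(\mathfrak l)\to U(\mathfrak l)$ is $G$-equivariant. Therefore
$$D_a(x)=\operatorname{sym}(e_a)^{-1}\operatorname{sym}(e_a\delta_a(x))$$
is a cocycle. It extends to a derivation of $\widehat Q$ with the first property.

Write $f_b$ as a quotient of homogeneous semi-invariants, and symmetrise both to obtain a central element $\hat f_b$. The derivation $D_a$ induces $\delta_a$ on PBW symbols. So $\det(D_a\hat f_b)$ has the nonzero symbol $\det(\delta_af_b)$. ∎

Call an element of $\widehat Q$ *$\mathfrak g$-finite* if it lies in a finite-dimensional $\operatorname{ad}\mathfrak g$-stable subspace. Since $\mathfrak g'\subset Q\subset\widehat Q$, we can also speak of $\mathfrak g'$-finite elements.

**Lemma 4.2.** *Let $D$ be a derivation of $\widehat Q$ such that $D(\mathfrak g)$ consists of $\mathfrak g$-finite elements. Then $(D+\operatorname{ad}b)(\mathfrak g')$ consists of $\mathfrak g'$-finite elements for some $b\in\widehat Q$. If $D(Q)\subset Q$, we may take $b\in Q$.*

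*Proof.* We first show that an $A'$-subbimodule $H\subset\widehat Q$ that is finitely generated on the right consists of $\mathfrak g'$-finite elements.

The PBW degree of $A'$ extends to $Q$. Extend it to the Ore extension $Q[t_1,\dots,t_r]$ by giving the $t_j$ a common degree, at least $1$ and at least the degree of every $[t_j,y]$ with $y\in\mathfrak g'$. The associated graded ring is a commutative polynomial ring over $\operatorname{gr}Q$. So the degree extends to $\widehat Q$, and $\operatorname{ad}\mathfrak g'$ does not raise it.

Clearing denominators, $H$ lies in a finite sum $a^{-1}\bigoplus_\alpha t^\alpha c^{-1}A'$, with $a\in\widehat Q$ and $c\in A'$. Hence the elements of $H$ of bounded degree form a finite-dimensional space, which is $\operatorname{ad}\mathfrak g'$-stable.

Now put $M^*=\{q\in Q:Mq\subset A\}$. This is a nonzero $A'$–$A$-bimodule, finitely generated on the right. By Moeglin's theorem [Mo], every nonzero ideal of an enveloping algebra over $k$ contains a nonzero semi-invariant. So $M^*M\cap A'$ contains a nonzero normal element $e'$. Put $M^\dagger=e'^{-1}M^*$, and write $1=\sum n_jm_j$ with $n_j\in M^\dagger$ and $m_j\in M$. (When $A=A'=M$, take $e'=1$. Moeglin's theorem is then not needed.)

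With $b=\sum n_jD(m_j)$, the Leibniz rule gives
$$D(y)+[b,y]=\sum_{j,l}n_j\,D(m_jyn_l)\,m_l.$$
The $A$-bimodules $P=MM^\dagger$ and $Y_0=AD(\mathfrak g)A$ are finitely generated on the right, the second by the hypothesis on $D$. By the Leibniz rule, $Y_1=Y_0P+PY_0+D(P)$ is also such a bimodule. For $y\in\mathfrak g'$ the displayed element lies in $H=M^\dagger Y_1M$, to which the first part applies. ∎

Apply Lemma 4.2 to each $D$ among $\operatorname{ad}t_1,\dots,\operatorname{ad}t_r,D_1,\dots,D_u$, and write $\widetilde D=D+\operatorname{ad}b$. For each $y\in\mathcal B'$ fix a monic polynomial $q_{D,y}$ with
$$q_{D,y}(\operatorname{ad}y)\,\widetilde D(y)=0.\tag{3}$$
An element $y\in\mathcal B'_0$ acts nilpotently on every finite-dimensional $\mathfrak g'$-module. For such $y$ we take $q_{D,y}$ to be a power of the variable.

## 5. Reduction modulo a prime

We need one more object from characteristic zero. Let $E_0\subset E$ be the subfield of homogeneous elements of degree zero. Fix a basis element $x_1$ of $\mathfrak l$, so that $E=E_0(x_1)$.

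The regular linear form $\chi_0=\chi/x_1$ has a solvable polarisation $\mathfrak p$ over $\overline{E_0}$ (Duflo, [D, 1.12.16–17]). That is, $\mathfrak p$ is a solvable subalgebra of codimension $m$ with $\chi_0([\mathfrak p,\mathfrak p])=0$. Its algebraic hull has the same derived algebra, so $\mathfrak p$ is algebraic by maximality. It therefore has a basis consisting of integral elements $h_j$ and nilpotent elements, with the span of the latter containing $[\mathfrak p,\mathfrak p]$. This basis is defined over a finite Galois extension $E_1/E_0$.

By Cassels' theorem [Ca], a finitely generated field of characteristic zero embeds in $\mathbb Q_p$ for infinitely many $p$, in such a way that finitely many prescribed nonzero elements become units. So for any finite $\Sigma\subset k^\times$ there are arbitrarily large primes $p$ and discrete valuation rings $\mathcal O\subset k$ with uniformiser $p$, residue field $\mathbb F_p$, and $\Sigma\subset\mathcal O^\times$. Put $\kappa=\overline{\mathbb F}_p$.

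If $\mathfrak g\not\cong\mathfrak g'$, then $1$ lies in the ideal of the equations defining isomorphisms. For large $\Sigma$ this identity reduces modulo $p$. **It therefore suffices to construct an isomorphism over $\kappa$ whenever $\Sigma$ and $p$ are large.**

Our constructions, for both Lie algebras, involve finitely many identities and non-vanishing conditions. We choose $\Sigma$ and $p$ so that all of them survive, as follows.

* The structure constants, matrix entries and values of weights on $\mathcal B$ lie in $\mathcal O$, and $\mathfrak s$ remains perfect. For the matrix $p$-th power, the nilpotent basis elements satisfy $x^{[p]}=0$ and the integral ones satisfy $x^{[p]}=x$.
* The $df_b$ remain a basis of the abelian algebra $\mathfrak l_\chi$. Over $\overline E$ it contains $i-u$ independent elements with $x^{[p]}=x$.
* Spread $E_1/E_0$ out to an étale Galois cover, and take a component of the special fibre. This gives a Galois extension of degree prime to $p$, over which $\mathfrak p$ and its basis have the same properties as before.
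* The $p$-adic order on $U(\mathfrak l_{\mathcal O})$ extends to a valuation on its division ring of fractions, with residue ring $\operatorname{Frac}U(\mathfrak l_{\mathbb F_p})$. Any finitely many nonzero elements of $\widehat Q$ are units for this valuation when $\Sigma$ is large. The same holds for $Q$ and $\Delta$. So the derivations, the determinant in Lemma 4.1, and the relations (2) and (3) can all be reduced.
* The roots of the $q_{D,y}$ lie in $\mathcal O$, and $p$ exceeds their degrees. Also $(\operatorname{ad}x)^{p-1}D_a(x)=0$ for each nilpotent basis element $x$ of $\mathfrak l$.

**From here to the end of Section 7, our symbols denote the reductions, with scalars extended to $\kappa$.**

**Lemma 5.1.** *We still have $Q=Q'$ and $\mathcal A=\mathcal A'$. Moreover $\dim\mathfrak g=\dim\mathfrak g'$, and $A$ and $A'$ have the same centre $Z$.*

*Proof.* Reducing $\mathcal B'$ gives a homomorphism $A'\to Q$. Its image generates $Q$ as a division ring, because the expressions for the elements of $\mathcal B$ as fractions also reduce. Both enveloping algebras are finite over central polynomial rings. Comparing transcendence degrees of centres gives $\dim\mathfrak g\le\dim\mathfrak g'$, with equality only if the map is injective. By symmetry it is injective. So the two $p$-adic valuations agree and $Q=Q'$.

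We may assume that $A'$ maps into $\mathcal A$ and $\mathfrak n'$ into $\mathfrak J$. The same argument shows that $U(\mathfrak r')\to\Delta$ is injective. Hence $\mathcal A'\subset\mathcal A$, and equality follows by symmetry.

Finally, take a finite set generating the characteristic zero bimodule $M$ on both sides. Reduce it, together with the relations expressing that it does so. This gives a nonzero finite $A$–$A'$-subbimodule of $Q$. Each centre preserves it, and so is integral over the other centre. Both centres are integrally closed [Z], so they coincide. ∎

## 6. The centre over the $p$-centre

Put $\xi(x)=x^p-x^{[p]}$ for $x\in\mathfrak l_{\mathbb F_p}$, and extend $\xi$ *linearly* over $\kappa$. It identifies $S(\mathfrak l)$ with the $p$-centre $Z_0$ of $U(\mathfrak l)$. Put $K_0=\operatorname{Frac}Z_0$. Let $K$ be the centre of $\widehat Q$, and let $K_s$ be the separable closure of $K_0$ in $K$.

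For central elements defined over $\mathbb F_p$, put $\{a,b\}=p^{-1}[\tilde a,\tilde b]\bmod p$, where $\tilde a,\tilde b$ are lifts. This defines a Poisson bracket on $K$. By Kac and Radul [KR] (a proof is also given in [T1]),
$$\{\xi(x),\xi(y)\}=-\xi([x,y]).\tag{4}$$

Write $\operatorname{ord}_\beta$ for the valuation given by order of vanishing at a point $\beta$ of an affine space.

**Proposition 6.1.**

1. *We have $[K:K_0]=p^i$ and $K^p\subset K_s$.*
2. *If $\beta\in\mathfrak l^*$ vanishes on $\mathfrak d$, every extension of $\operatorname{ord}_\beta$ from $K_0$ to $K_s$ is integer-valued.*
3. *The field $K_s$ embeds over $K_0$ in the completion of $K_0$ for $\operatorname{ord}_0$.*

The degree in part 1 is known: it is the first Kac–Weisfeiler conjecture for large $p$ [PS, MST]. We use induction from a polarisation, as in [MST], to control the field itself.

We also use the theorem of Jacobson and Cartier [Sp, §11.1]. Let $\mathcal F$ be an $E$-space of derivations of $E$, of finite dimension $j$, closed under brackets and $p$-th powers. Then $[E:E^{\mathcal F}]=p^j$. Moreover, an $E$-space with an $\mathcal F$-connection respecting brackets and $p$-th powers is spanned by its invariants.

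*Proof.* The theorem applies to the image $\mathcal F$ of $E\otimes\mathfrak l$, and gives $[E^{\mathfrak l}:E^p]=p^i$. Symbols of central elements are invariant, so $[K:K_0]\le p^i$. Since $[\widehat Q:K_0]=p^n$, the central division algebra $\widehat Q$ over $K$ has degree at least $p^m$.

Identify $K_0$ with $E^p$ by $\xi(x)\mapsto\chi(x)^p$ for $x\in\mathfrak l_{\mathbb F_p}$. Let $\widetilde E$ be obtained from $E_1(x_1)$ by adjoining roots of
$$w_j^p-w_j=\chi(h_j)^p.$$
It is separable over $E$. Define a character $\lambda$ of $\mathfrak p$ by $\lambda(h_j)=w_j$, and by $\lambda=\chi$ on the nilpotent basis elements. It has $p$-character $\chi|_{\mathfrak p}$.

Induction between reduced enveloping algebras now gives a module of dimension $p^m$ over $\widehat Q\otimes_{K_0}\widetilde E$. After extending scalars to an algebraic closure, this algebra is a matrix algebra of size at least $p^m$ over the corresponding scalar extension of $K$. So the size is exactly $p^m$, and $K$ acts on the module by scalars. This gives $[K:K_0]=p^i$ and an embedding $K\subset\widetilde E$ over $K_0$. The separable closure of $E^p$ in $\widetilde E$ is $\widetilde E^p$. Thus $K^p\subset K_s\subset\widetilde E^p$, proving part 1.

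Put $s=x_1^p$ and $c_j=\chi_0(h_j)^p$. Then
$$K_0=E_0^p(s),\qquad \widetilde E^p=E_1^p(s)(w_j)_j,\qquad w_j^p-w_j=c_js,$$
and $\operatorname{ord}_0$ is the $s$-adic valuation. Let $\Gamma=\operatorname{Gal}(E_1/E_0)$ act on the coefficients of $E_1^p((s))$. In this field, $w^p-w=cs$ has the solution $w(c)=-\sum_{l\ge0}(cs)^{p^l}$.

Let $\Omega$ be generated over $E_1^p(s)$ by the $w(c)$, where $c$ runs through the $\Gamma$-conjugates of the $c_j$. It contains a copy of $K_s$. It is Galois over $K_0$, with group $\Pi\rtimes\Gamma$ for an elementary abelian $p$-group $\Pi$. One extension of $\operatorname{ord}_0$ to $\Omega$ is integer-valued, hence all are. This proves part 2 for $\beta=0$.

For a character $\psi$ of $\mathfrak l$, the automorphism $x\mapsto x+\psi(x)$ of $U(\mathfrak l)$ adds $\psi(x)^p-\psi(x^{[p]})$ to $\xi(x)$, for each basis element $x$. These automorphisms preserve $K_s$ and realise all translations by points vanishing on $\mathfrak d$. Part 2 follows.

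The $K_0$-embeddings $K_s\to\Omega$ form a transitive $(\Pi\rtimes\Gamma)$-set whose cardinality is a power of $p$. The number of $\Pi$-orbits divides both this cardinality and $|\Gamma|$, so it is one. The set is thus an affine space over $\mathbb F_p$, on which $\Gamma$ acts by affine maps. As $p\nmid|\Gamma|$, the barycentre of an orbit is a fixed point. That embedding lands in $E_0^p((s))$, proving part 3. ∎

**Proposition 6.2.** *An element of $K$ killed by $D_1,\dots,D_u$ lies in $K_s$.*

*Proof.* Every derivation in characteristic $p$ satisfies
$$D(x^p)=(\operatorname{ad}x)^{p-1}D(x).\tag{5}$$
So the $D_a$ kill $K_0$. Their restrictions to $K$ are independent over $K$, by the determinant in Lemma 4.1. We will show that $u_1=\dim_K\operatorname{Der}_{K_0}K$ is at most $u$. Then the $D_a$ span this space, and their common kernel is $K_0K^p$, which lies in $K_s$.

For a restricted $\mathfrak l$-module $W$, let $\mathcal C(W)$ be the space of cocycles $\delta:\mathfrak l\to W$ with $\delta(x^{[p]})=x^{p-1}\cdot\delta(x)$ for each basis element $x$. By (5), $\mathcal C(U(\mathfrak l))$ is the module of $Z_0$-linear derivations of $U(\mathfrak l)$. Every derivation of $K$ extends to $\widehat Q$, uniquely up to an inner one. So this module has rank $(p^n-p^i)+u_1p^i$ over $Z_0$. Taking symbols gives $\operatorname{gr}\mathcal C(U(\mathfrak l))\subset\mathcal C(S(\mathfrak l))$. Hence
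$$(p^n-p^i)+u_1p^i\le\dim_{E^p}\mathcal C(E).\tag{6}$$

Extend $\delta\in\mathcal C(E)$ linearly to $E\otimes\mathfrak l$. It defines a module $P=E\oplus E\varepsilon$, with $x\varepsilon=\delta(x)$, over the smash product of $E$ with the restricted enveloping algebra of $\mathfrak l$.

An element $\theta\in\mathfrak l_\chi$ commutes with $E$ in the smash product. Its powers there can therefore be computed by treating its coefficients as constants, so $\theta^p=\theta^{[p]}$. Since $\theta^2$ kills $P$, we get $\delta(\theta^{[p]})=0$. The $p$-map of the abelian algebra $\mathfrak l_\chi$ is semilinear of rank at least $i-u$. Hence the restrictions $\delta|_{\mathfrak l_\chi}$ lie in an $E$-space of dimension at most $u$.

The cocycle $\delta$ is a Poisson derivation of $E$. So the coordinates $\delta(df_b)=\delta(f_b)$ of its restriction lie in $E^{\mathfrak l}$. The restrictions therefore form an $E^{\mathfrak l}$-space of dimension at most $u$.

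If $\delta|_{\mathfrak l_\chi}=0$, the action on $P$ factors through $\mathcal F$. By the theorem of Jacobson and Cartier, $P$ has an invariant $a+b\varepsilon$ with $b\ne0$. Then $\delta$ is the coboundary of $-a/b$. Coboundaries form an $E^p$-space of dimension $p^n-p^i$.

So the right side of (6) is at most $(p^n-p^i)+up^i$, and $u_1\le u$. ∎

## 7. Proof of Theorem A

Define a linear map $\eta:\mathfrak g\to A$ by
$$\eta(x)=x^p\quad(x\in\mathcal B_0),\qquad\quad \eta(c)=c^p-c^{p^2}\quad(c\in\mathcal B_1).$$
On $\mathfrak d$ we have $\eta=\xi$. For $c\in\mathcal B_1$, the element $\sigma(c)$ commutes with $c^\circ$ and is defined over $\mathbb F_p$. So $c^{[p]}=\sigma(c)=\sigma(c)^{[p]}$, and
$$\eta(c)=\xi(c^\circ)-\xi(c)^p.\tag{7}$$
Thus $R=\kappa[\eta(\mathfrak g)]$ lies in $Z\cap Z_0$. By PBW it is a polynomial ring over which $A$ is finite. We identify its spectrum with $\mathfrak g^*$.

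Since $p$-th powers of central elements are Poisson central, (4) and (7) give
$$\{\eta(x),\eta(y)\}=-\eta([x,y]_N).\tag{8}$$
This is a congruence modulo $p^2$ in $U(\mathfrak g_{\mathcal O})$. Its primed version is therefore also valid when the bracket is computed in $\widehat Q$.

**Lemma 7.1.** *We have $R'\subset K_s$, and symmetrically $R\subset K'_s$.*

*Proof.* Let $y\in\mathcal B'$, and let $\widetilde D$ be as in (3). By (5), $\widetilde D(\eta'(y))=P(\operatorname{ad}y)\widetilde D(y)$. Here $P(Y)=Y^{p-1}$ if $y\in\mathcal B'_0$, and
$$P(Y)=Y^{p-1}-Y^{p^2-1}=Y^{p-1}(1-Y^{p-1})^p$$
if $y\in\mathcal B'_1$. The polynomial $q_{D,y}$ has degree less than $p$ and roots in $\mathbb F_p$, all zero in the first case. So it divides $P$, and $\widetilde D(\eta'(y))=0$.

For $D=\operatorname{ad}t_j$, the correcting element $b$ lies in $Q$ and commutes with $\eta'(y)\in Z$. Hence $\eta'(y)$ commutes with every $t_j$ and lies in $K$. It is then killed by every $D_a$, and Proposition 6.2 applies. ∎

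Put $L=K_s\cap\operatorname{Frac}Z$. It contains $R$ and $R'$.

**Lemma 7.2.** *If $\beta\in\mathfrak g^*$ vanishes on $\mathfrak d$, every extension of $\operatorname{ord}_\beta$ from $\operatorname{Frac}R$ to $L$ is integer-valued.*

*Proof.* The elements $\tau_j=\xi(t_j)$ are algebraically independent over $L$. Extend the given valuation to $L(\tau)$ as the Gauss valuation with each $\tau_j$ of value $1$, and then extend it to $K_s$. On $R[\tau]$ it is $\operatorname{ord}_{(\beta,0)}$.

By (7), $Z_0$ is obtained from $R[\tau]$ by the Artin–Schreier equations $\xi(c)-\xi(c)^p=\eta(c)+\xi(\sigma c)$. So it is finite étale over $R[\tau]$. On $Z_0$ the valuation is therefore the order at some point above $(\beta,0)$. That point vanishes on $\mathfrak d$, and Proposition 6.1(2) applies. ∎

**Lemma 7.3.** *Let $z$ be an element of an extension field, integral over $\kappa[X_1,\dots,X_q]$, with minimal polynomial $P(Y,X)$. Suppose that every extension of $\operatorname{ord}_0$ to $\kappa(X,z)$ is integer-valued. Then the lowest homogeneous part $P_{\rm low}$ of $P$ contains a pure power of $Y$.*

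*Proof.* The roots of $P$ have valuations in $\mathbb Z_{\ge0}\cup\{\infty\}$. Suppose that exactly $e$ of them have positive valuation. Then the coefficient of $Y^e$ has order zero. For $j<e$, the coefficient of $Y^j$ has order at least $e-j$. ∎

### Step 1. A homomorphism of nilshadows

Fix an embedding as in Proposition 6.1(3), and identify $Z_0$ with $S(\mathfrak l)$ through $\xi$. Each element of $K_s$ becomes a Laurent series of homogeneous rational functions on $\mathfrak l^*$. Let $v$ be the resulting valuation on $L$, extended in any way to $\operatorname{Frac}Z$. By (7), $\eta(x)$ has leading term $x^\circ$. So $v$ restricts to $\operatorname{ord}_0$ on $R$.

Let $I\subset R$ be the ideal of the origin. By PBW there is an integer $q$ with $J^q\subset\eta(\mathfrak n)A\subset IA$. The Cayley–Hamilton theorem for the finite $R$-module $A$ then gives
$$v(z)\ge j\qquad(z\in Z\cap J^{qj}).\tag{9}$$

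For $y\in\mathfrak g'$, the element $\eta'(y)$ is integral over $R$. Its expansion therefore has the form
$$\eta'(y)=\beta(y)+F(y)+\text{terms of degree}\ge2,$$
with $\beta(y)\in\kappa$ and $F(y)$ homogeneous of degree one.

Let $P$ be the minimal polynomial of $\eta'(y)-\beta(y)$ over $R$. Taking leading terms gives
$$P_{\rm low}\big(F(y),(x^\circ)_{x\in\mathcal B}\big)=0.\tag{10}$$
By Lemmas 7.2 and 7.3, this equation shows that $F(y)$ is integral over $S(N)$. So it is a linear polynomial, and it lies in $N$.

Since $K_s/K_0$ is separable, the bracket on $K_s$ is determined from (4) by the chain rule. It can thus be computed term by term on expansions. The bracket of terms of degrees $a$ and $b$ has degree $a+b-1$. The primed version of (8) now shows that $F:N'\to N$ is a Lie homomorphism, and that $\beta$ kills $[N',N']\supset\mathfrak s'$.

Also $\eta'(\mathfrak n')\subset Z\cap\mathfrak J\subset J$, so $\beta$ kills $\mathfrak n'$ by (9). Thus $\beta$ vanishes on $\mathfrak d'$.

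### Step 2. The map $F$ is bijective

Use the coordinates $\eta'(y)-\beta(y)$, $y\in\mathcal B'$, on $R'$. For $x\in\mathfrak g$, let $P'$ be the minimal polynomial of $\eta(x)$ over $R'$. By Lemma 7.1, the primed Lemma 7.2 and Lemma 7.3, $P'_{\rm low}$ contains a pure power of $Y$. Taking leading terms for $v$ gives
$$P'_{\rm low}\big(x^\circ,(F(y))_{y\in\mathcal B'}\big)=0.$$
So a power of $x^\circ$ lies in the ideal of $S(N)$ generated by $F(N')$. Hence $x^\circ\in F(N')$. Thus $F$ is onto, and the dimensions are equal.

### Step 3. The map $F$ respects the characters in $\Lambda$

We first give a way to evaluate $F$. Fix $y\in\mathcal B'$ and $\ell\in\mathfrak g^*$. Consider the finite-dimensional simple $A$-modules over $\overline{\kappa((s))}$ on which $R$ acts through the point $s\ell$.

> **(∗)** *Suppose that on each of these modules $\eta'(y)$ acts by a power series in $s$ with linear coefficient $a$. Then $\ell(F(y))=a$.*

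Indeed, let $P$ be as in Step 1. Since $A$ is a finite faithful $R[\eta'(y)]$-module, every root of $P(Y,s\ell)$ is the value of $\eta'(y)-\beta(y)$ on one of these modules. So the lowest homogeneous part of $P(Y,s\ell)$ is a constant times a power of $Y-as$. This part equals $P_{\rm low}(Y,s\ell)$, because the latter is nonzero. By (10) it vanishes at $Y=s\,\ell(F(y))$. This proves (∗).

We claim that
$$\mu(F(y))=\mu'(y)\qquad(\mu\in\Lambda,\ y\in\mathfrak g').\tag{11}$$
For $y\in\mathfrak s'$ both sides vanish, because $F(\mathfrak s')\subset[N,N]\subset\mathfrak d$.

For the other basis elements use (∗) with $\ell=\mu$. The modules are killed by $\eta(\mathfrak n)$, hence by $J$. If $y\in\mathfrak n'$, then $\eta'(y)\in J$ acts as zero, as required.

Let $y\in\mathcal B'_1$. The image of $\eta'(y)$ in $U(\mathfrak r)$ is $\varphi_y^p-\varphi_y^{p^2}$. So $\varphi_y$ is integral over the centre of $U(\mathfrak r)$, and therefore belongs to it.

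On one of our modules, the centre of $U(\mathfrak s)$ acts by a $\kappa$-valued character, since $\xi(\mathfrak s)$ acts as zero. This character specialises $\varphi_y$ to a polynomial $\psi\in S(\mathfrak a)$, and $\partial_\mu\psi=\mu'(y)$ by (2).

Let $w$ be the vector of scalars by which the elements $c^p$, $c\in\mathcal B_1$, act. Coordinatewise, $w-w^p=s\mu$. So $w=w_0+s\mu+O(s^p)$ with $w_0$ constant. The element $\varphi_y^p$ acts by $\psi^{(p)}(w)$, where $\psi^{(p)}$ is obtained by raising the coefficients of $\psi$ to the $p$-th power. Since $\mu$ and $\mu'(y)$ are defined over $\mathbb F_p$, this series has linear coefficient $\mu'(y)$. The series for $\varphi_y^{p^2}$ has no linear term. This proves (11).

### Step 4. Matching the gradings

Identify $T$ with $T'$ by Proposition 3.2. The two gradings give actions $\alpha,\alpha'$ of $T(\kappa)$ on $\mathcal A$, and both preserve $Z$. Let $\rho$ be the action of $T$ on $N$. Let $\rho'$ be the action on $N$ transported from $N'$ by $F$.

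The valuation $v$ restricts to $\operatorname{ord}_0$ on $R$, and by Step 2 it restricts to $\operatorname{ord}_\beta$ on $R'$. These restrictions are fixed by $\alpha$ and $\alpha'$ respectively. Each has finitely many extensions to $\operatorname{Frac}Z$, and $T(\kappa)$ is divisible. So both actions fix $v$.

They therefore act on the space $\{v\ge1\}/\{v>1\}$. Embed $N$ in this space by $x\mapsto[\eta(x)]$. Then $F(y)$ corresponds to $[\eta'(y)-\beta(y)]$. Hence $\alpha_t$ and $\alpha'_t$ preserve $N$, and act on it as $\rho(t^p)$ and $\rho'(t^p)$.

Both actions are trivial on $\mathcal A/\mathfrak J$. By (2) they agree on $\mathfrak J/\mathfrak J^2$, and so on all of $\operatorname{gr}_{\mathfrak J}\mathcal A$. Thus each $\theta$ in the group generated by the $\alpha'_t\alpha_t^{-1}$ satisfies
$$(\theta-1)^jZ\subset Z\cap\mathfrak J^j=Z\cap J^j.$$
By (9), $\theta$ acts unipotently on $N$.

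Let $\mathcal U\subset\operatorname{Aut}N$ be the group generated by the elements $\rho'(t)\rho(t)^{-1}$. They form an irreducible family containing $1$, so $\mathcal U$ is closed and connected. It is normalised by $\rho(T)$, and we have just shown that it is unipotent. Conjugacy of maximal tori in $\mathcal U\rtimes T$ gives $\gamma\in\mathcal U$ with $\gamma\rho'(t)\gamma^{-1}=\rho(t)$ for all $t$.

Each linear form $\mu\in\Lambda$ is fixed by $\rho$, and by $\rho'$ in view of (11). So it is fixed by $\gamma$. Consequently $\Phi=\gamma F:N'\to N$ is a Lie isomorphism with
$$\Phi(\mathfrak g'_{\mu'})=\mathfrak g_\mu,\qquad\mu\circ\Phi=\mu'\qquad(\mu\in\Lambda).$$
By (1), $\Phi$ is an isomorphism $\mathfrak g'\to\mathfrak g$ over $\kappa$. By Section 5, this proves Theorem A. ∎

## 8. Proof of Theorem B

Let $k_0$ be the ground field and $k$ its algebraic closure. Compose the given isomorphism with an automorphism $x\mapsto x+\psi(x)$, for a suitable character $\psi$. We may then assume that $A=A'$ as augmented $k_0$-algebras. Extend scalars to $k$. By Theorem A, $\mathfrak g'$ is solvable. So $\mathfrak s=\mathfrak s'=0$, and $N$ is nilpotent.

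Put $\mathfrak b=[N,N]$ and $W=\mathfrak n/\mathfrak b$. By (1), $\mathfrak b$ is the smallest ideal inside $\mathfrak n$ such that $\mathfrak n/\mathfrak b$ is a semisimple $\mathfrak g$-module with no trivial summand. So it is independent of $\mathfrak c$ and is defined over $k_0$. We have $\mathfrak g/\mathfrak b=\mathfrak a\ltimes W$. Let $\mathfrak a_0\subset\mathfrak a$ be the common kernel of the weights.

**Two linear maps.** Let $y\in\mathfrak n'$. Then $\operatorname{ad}y$ is a locally nilpotent derivation of the domain $U(\mathfrak g/\mathfrak b)$. A weight vector $w\in W$ is normal, so $[y,w]$ is a multiple of $w$. The degree attached to a locally nilpotent derivation is additive, so $[y,w]=0$.

The image of $y$ therefore lies in the centraliser of $W$, which is the polynomial ring $S(W\oplus\mathfrak a_0)$. It also lies in the ideal generated by $W$. Let $\lambda_1(y)\in W$ be its linear term. By (2), $\lambda_1(\mathfrak n'_{\mu'})\subset W_\mu$.

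For $y\in\mathfrak g'$, let $\lambda_0(y)\in\mathfrak a$ be the linear term of its image in $A/J=S(\mathfrak a)$. By (2), this image lies in $\mathfrak a+S(\mathfrak a_0)$.

Both $\lambda_0$ and $\lambda_1$ are defined over $k_0$. Let $\mathcal X$ be the $k_0$-variety of isomorphisms $\mathfrak g'\to\mathfrak g$ that induce $\lambda_0:\mathfrak g'\to\mathfrak a$ and $\lambda_1:\mathfrak n'\to W$.

**The variety $\mathcal X$ is nonempty.** As in Section 5, it suffices to show that $\Phi$ is a point of its reduction. Choose $\mathcal B_1$ to contain lifts $c$ of a basis of $\mathfrak a_0$. For these, $c^p=\xi(c)$ lies in $Z\cap Z_0$.

Replace their generators $c^p-c^{p^2}$ of $R$ by $c^p$. The order valuation at the origin of the new polynomial ring extends $\operatorname{ord}_0$, and the leading terms of the generators are unchanged. So (∗) holds for the new ring, with the same proof. We apply it twice.

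* Let $y\in\mathcal B'_0$, and let $\ell$ vanish on $\mathfrak b$. The modules in (∗) are killed by $\xi(\mathfrak b)$, hence by $\mathfrak b$. The image of $y$ in $S(W\oplus\mathfrak a_0)$ has coefficients in $\mathbb F_p$, so $y^p$ acts by the value of this polynomial at $s\ell$. Hence $F(y)\equiv\lambda_1(y)\pmod{\mathfrak b}$.
* Let $y\in\mathcal B'_1$ and $\ell\in\mathfrak a^*$. The computation in Step 3 gives the linear coefficient $d\varphi_y(w_0)(\ell)$, where now $w_0$ vanishes on $\mathfrak a_0$. Since $\varphi_y\in\mathfrak a+S(\mathfrak a_0)$, this equals $\ell(\lambda_0(y))$.

So $F$ induces $\lambda_0$ and $\lambda_1$, and $F(\mathfrak n')=\mathfrak n$ by dimension. It follows that $\rho$ and $\rho'$ agree on $\mathfrak a$ and on $W$. Thus $\gamma$ acts trivially on both, and $\Phi$ also induces $\lambda_0$ and $\lambda_1$.

**Descent.** The variety $\mathcal X$ is a torsor under the $k_0$-group $H$ of automorphisms of $\mathfrak g$ that act trivially on $\mathfrak a$ and $W$. Let $\theta\in H(k)$ be semisimple. Then $\mathfrak g^\theta+\mathfrak b=\mathfrak g$.

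We may choose $\mathfrak c$ to be a Cartan subalgebra of $\mathfrak g^\theta$. Then $\mathfrak g^\theta$ is graded, so by (1) it is a subalgebra of $N$. It supplements $[N,N]$ in the nilpotent algebra $N$, so it is all of $N$, and $\theta=1$.

Thus $H$ is unipotent. Torsors under unipotent groups in characteristic zero are trivial, so $\mathcal X(k_0)\ne\varnothing$. ∎
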